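\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
{\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}

\title[Equations of mean curvature type in three variables]{Lipschitz bounds and Bernstein's theorem for equations of mean curvature type in three variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove interior gradient and curvature estimates for equations of mean curvature type in three variables whose coefficients are smooth functions of the unit normal. No variational structure, symmetry or smallness is assumed. In particular every entire solution is affine. In four or more variables we show that the gradient estimate fails if the coefficients are only H\"older continuous at vertical tangent planes.
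\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper asks when a bound on the oscillation of a solution of a degenerate quasilinear equation forces a bound on its gradient. For coefficients depending only on the gradient, Andrews and Clutterbuck settled the question for parabolic equations in one space variable \cite{AC1}, and in higher dimensions they treated periodic solutions and boundary value problems \cite{AC2}. Their method needs no divergence structure, but the higher-dimensional estimates are global in space. Local estimates are harder to obtain, even for stationary solutions. We prove them here for the equation
\begin{equation}\label{eq:main}
a^{ij}(Du)D_iD_ju=0
\end{equation}
in three variables, when it degenerates in the same way as the minimal surface equation.

Let $u$ be defined on a domain in $\RR^n$. Write $\Sigma$ for its graph, $\nu$ for the upward unit normal and $A=d\nu$ for the shape operator. If $\pi:\nu^\perp\to\RR^n$ is the horizontal projection, the relation $\pi\, a(\nu)\,\pi^*=[a^{ij}(Du)]$ defines a symmetric endomorphism $a(\nu)$ of $\nu^\perp$, and \eqref{eq:main} becomes
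\begin{equation}\label{eq:geom}
\tr\big(a(\nu)A\big)=0.
\end{equation}
The minimal surface equation is the case $a=I$. We always take $a^{ij}$ smooth on $\RR^n$. The equation is of \emph{mean curvature type} if the eigenvalues of $a$ lie between two positive constants, and we call it \emph{smooth at infinity} if in addition $a$ extends smoothly to the closed upper hemisphere.

For $n=2$, following work of Finn \cite{Finn1}, Simon \cite{Simon2D} proved gradient and curvature estimates for all equations of mean curvature type, using the quasiconformality of the Gauss map. For $n\geq3$ the theory has rested on the calculus of variations. The gradient estimate of Bombieri, De Giorgi and Miranda \cite{BDM} extends to critical points of elliptic integrals $\int_\Sigma F(\nu)$ \cite{LU,SimonGrad}. For these, entire solutions are affine when $n=3$ by a theorem of Simon \cite{SimonBern}, and need not be when $n=4$ by an example of Mooney and Yang \cite{MY}. The variational equations are very special, since $a$ must be a multiple of $\bar\nabla^2F+FI$ for a single function $F$ on the sphere. Maximum principle arguments \cite{Korevaar,Clutterbuck} avoid integration, but require smallness or symmetry in the dependence on $\nu$. As far as we know, neither the gradient estimate nor Bernstein's theorem was known for a general equation \eqref{eq:geom} in any dimension $n\geq3$.

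We show that if $n=3$ and the equation is smooth at infinity, then every solution on a ball $B_R$ satisfies
$$
|Du(0)|\leq \exp\left(C+\frac{C\osc u}{R}\right)\qquad\text{and}\qquad |A|(0)\leq\frac CR,
$$
where $C$ depends only on the equation. In view of \cite{MY}, it follows that Bernstein's theorem holds throughout this class precisely when $n\leq3$.

Our starting point is the method of \cite{BDM}. On a minimal graph the vertical component $w$ of the normal satisfies $\Delta w+|A|^2w=0$, and the gradient estimate comes from integrating this against suitable test functions. For \eqref{eq:geom} the corresponding equation has an additional term of size $|A||\nabla w|$, with a large coefficient and no sign. This term matters only where the graph is almost a vertical cylinder. When $n=3$ the cross-section of such a cylinder is a surface, whose normal lies in $S^2$. We show that the bad term can then be absorbed into a divergence by solving two linear equations on $S^2$, and that the topology of the sphere makes both solvable.

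In Section \ref{sec:div} we construct this divergence form, and in Section \ref{sec:grad} we deduce area bounds and the gradient estimate. Section \ref{sec:limits} shows that limits of solutions are smooth. Since the graphs minimize no functional, we replace the usual comparison of areas by a measure estimate for their vertical translates. The curvature estimate and Bernstein's theorem follow in Section \ref{sec:curv}. In Section \ref{sec:examples} we show that for $n\geq4$ the gradient estimate is false for general equations of mean curvature type. Two cases of that estimate are left open: equations smooth at infinity with $n\geq4$, and equations with $n=3$ which are not smooth at infinity. An appendix collects the results we need from elliptic theory.

\section{Divergence form of the linearised equation}\label{sec:div}

Until Section \ref{sec:examples} we assume that $n=3$ and that the equation is smooth at infinity, and we extend $a$ to a smooth positive definite field on all of $S^3$. Positive constants $c$ and $C$ depend only on $a$ unless stated otherwise. Points of $\RR^4$ are written $X=(x,z)$, and $e$ is the vertical unit vector. Balls in $\RR^3$ are denoted by $B_r$ and balls in $\RR^4$ by $\BB_r$.

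The symbols $\nabla$, $\dv$ and $d\mu$ refer to $\Sigma$, and $\bar\nabla$ is the connection on the sphere. The tangent spaces of $\Sigma$ at $X$ and of $S^3$ at $\nu(X)$ coincide, and $\nabla_i(M(\nu))=A_{ij}\bar\nabla_jM$ for any tensor field $M$ on the sphere. We put
$$
w=\nu\cdot e=(1+|Du|^2)^{-1/2},\qquad e^T=e-w\nu .
$$
Then $w\,d\mu=dx$, $\nabla w=Ae^T$ and $\nabla e^T=-wA$.

\begin{theorem}\label{thm:div}
There is a smooth field $M(\nu)$ of endomorphisms of $\nu^\perp$ on the closed upper hemisphere, with $M\xi\cdot\xi\geq c|\xi|^2$, such that on the graph of every solution
\begin{equation}\label{eq:key}
\dv\big(M(\nu)\nabla w\big)+c\,w|A|^2\leq0.
\end{equation}
\end{theorem}

\begin{remark}
In the variational case $a=\bar\nabla^2F+FI$ is a Codazzi tensor, and one can take $M=a$. In general the field we construct is not symmetric.
\end{remark}

\begin{proof}
The Codazzi equations give $\nabla^2w=\nabla_{e^T}A-wA^2$. Differentiating \eqref{eq:geom} in the direction $e^T$, we obtain
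$$
a^{ij}\nabla_i\nabla_jw+A_{ij}\bar\nabla_ka^{ij}\,\nabla_kw+w\tr(aA^2)=0,
$$
where indices now refer to an orthonormal frame. Let $N=ma+S$, where the positive function $m$ and the skew field $S$ on the hemisphere are to be chosen. Then
\begin{equation}\label{eq:T}
\dv(N\nabla w)=-mw\tr(aA^2)+T(\nu,A)\cdot\nabla w,\qquad
T^k=A_{ij}\big(\bar\nabla_jN^{ik}-m\bar\nabla_ka^{ij}\big).
\end{equation}
The vector $T(\nu,A)$ is defined for all symmetric $A$, and is linear in $A$. We will arrange that
\begin{equation}\label{eq:goal}
T(\nu,A)=0\quad\text{whenever}\quad \nu\cdot e=0,\quad Ae=0,\quad \tr(a(\nu)A)=0.
\end{equation}

The equator $S^2=\{\nu\cdot e=0\}$ is totally geodesic and $e$ is parallel along it. Use a frame with $e_1,e_2$ tangent to $S^2$ and positively oriented, and $e_3=e$. Under the conditions in \eqref{eq:goal} only $i,j\in\{1,2\}$ contribute to $T^k$, so only the values of $m$ and $S$ on $S^2$ are involved. Let $\gamma$ be the restriction of the form $a$ to $TS^2$, so that $\gamma_{ij}A_{ij}=0$, and let $\epsilon_{ij}$ be the area form of $S^2$.

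First take $k\in\{1,2\}$. Put $b=m\gamma$ and $S^{ik}=s\,\epsilon_{ik}$ for a function $s$, and define a one-form on $S^2$ by $\omega_i=\bar\nabla_1b_{i2}-\bar\nabla_2b_{i1}$. Using $\gamma_{ij}A_{ij}=0$ and the symmetry of $A$,
$$
T^k=A_{ij}\big(\bar\nabla_jb_{ik}-\bar\nabla_kb_{ij}+\epsilon_{ik}\bar\nabla_js\big)
=A_{ij}\,\epsilon_{jk}\big(\omega_i+\bar\nabla_is\big).
$$
So we need $\omega$ to be exact. With $\tilde\gamma=(\tr\gamma)I-\gamma$, which is positive definite, we have
$$
\bar\nabla_1\omega_2-\bar\nabla_2\omega_1
=\bar\nabla_1\bar\nabla_1b_{22}-\bar\nabla_1\bar\nabla_2b_{21}-\bar\nabla_2\bar\nabla_1b_{12}+\bar\nabla_2\bar\nabla_2b_{11}
=\bar\nabla_i\bar\nabla_j(m\tilde\gamma_{ij}).
$$
By Lemma \ref{lem:adjoint} there is a smooth $m>0$ for which this vanishes. Since $S^2$ is simply connected, we can then choose $s$ with $ds=-\omega$.

Now take $k=3$. The components $Z_i=N^{i3}$ are still at our disposal, through the choice of $S^{i3}=-S^{3i}$, and
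$$
T^3=A_{ij}\big(\bar\nabla_jZ_i-m\bar\nabla_3a^{ij}\big).
$$
By Lemma \ref{lem:hopf} we can choose $Z$ so that the symmetric part of the bracket is a multiple of $\gamma$ at each point. Then $T^3=0$, and \eqref{eq:goal} holds. Extend $m>0$ and $S$ smoothly to the hemisphere.

We claim that on the graph of a solution
\begin{equation}\label{eq:Tbound}
|T(\nu,A)|\leq C\big(w|A|+|\nabla w|\big).
\end{equation}
This is clear if $w\geq\frac12$. Otherwise, transport $A$ along the meridian to a tensor $A_0$ at the nearest point $\nu_0$ of the equator. The direction of $e^T$ is carried to $e$, so $|A_0e|\leq C|\nabla w|$. Also $|\tr(a(\nu_0)A_0)|\leq Cw|A|$ by \eqref{eq:geom}, and $|T(\nu,A)|\leq|T(\nu_0,A_0)|+Cw|A|$. Thus $A_0$ is within distance $C(w|A|+|\nabla w|)$ of the subspace described in \eqref{eq:goal}, and \eqref{eq:Tbound} follows.

From \eqref{eq:T}, \eqref{eq:Tbound} and Young's inequality,
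$$
\dv(N\nabla w)\leq-c\,w|A|^2+C|\nabla w|^2 .
$$
Finally let $M=\exp(-Kw)N$. Then
$$
\dv(M\nabla w)=\exp(-Kw)\big(\dv(N\nabla w)-Km\,a\nabla w\cdot\nabla w\big),
$$
and \eqref{eq:key} holds if $K$ is large.
\end{proof}

\section{Estimate on the gradient}\label{sec:grad}

We first draw from \eqref{eq:key} the stability inequality and the area bound which in the variational case come from minimality. Put $v=-\log w\geq0$. Then \eqref{eq:key} gives
\begin{equation}\label{eq:v}
\dv(M\nabla v)\geq c\big(|A|^2+|\nabla v|^2\big).
\end{equation}
Let $H=\tr A$. Since $\dv e^T=-wH$ and $|e^T|^2=1-w^2$, any smooth $\tau=\tau(z)$ and any smooth $f$ with compact support in $\Sigma$ satisfy
\begin{equation}\label{eq:height}
\int_\Sigma\tau'(1-w^2)f\,d\mu=\int_\Sigma\tau\,\big(wHf-e^T\cdot\nabla f\big)\,d\mu .
\end{equation}
If $\eta$ depends only on $x$, then $e^T\cdot\nabla\eta=-w\,\nu\cdot D\eta$.

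\begin{lemma}\label{lem:integral}
For any solution and any Lipschitz $\varphi$ with compact support in $\Sigma$,
\begin{equation}\label{eq:stab}
\int_\Sigma\big(|A|^2+|\nabla v|^2\big)\varphi^2\,d\mu\leq C\int_\Sigma|\nabla\varphi|^2\,d\mu.
\end{equation}
If the solution is defined on $B_{4r}$ and $J$ is an interval of length $\ell$, then
\begin{equation}\label{eq:area}
\mu\big(\Sigma\cap(B_r\times J)\big)\leq Cr^2(r+\ell).
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{eq:stab}, multiply \eqref{eq:v} by $\varphi^2$, integrate by parts and use Young's inequality.

Next let $\eta=\eta(x)$ be a standard cutoff function equal to $1$ on $B_{2r}$ and supported in $B_{3r}$. Multiply \eqref{eq:key} by $\eta^2$ and integrate by parts twice:
$$
c\int_\Sigma w|A|^2\eta^2\,d\mu\leq-\int_\Sigma w\dv\big(M^*\nabla\eta^2\big)\,d\mu
\leq C\int_\Sigma w\big(|D^2(\eta^2)|+|A|\,\eta\,|D\eta|\big)\,d\mu .
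$$
Since $w\,d\mu=dx$, this gives $\int_{B_{2r}}|A|^2dx\leq Cr$, and hence $\int_{B_{2r}}|A|\,dx\leq Cr^2$. In \eqref{eq:height} take $\tau$ non-decreasing with $0\leq\tau\leq2\ell$ and $\tau'=1$ on $J$, and let $f=f(x)$ be a cutoff function for $B_r$ supported in $B_{2r}$. Then
$$
\int_{\Sigma\cap(B_r\times J)}(1-w^2)\,d\mu\leq C\ell\int_{B_{2r}}\big(|A|+r^{-1}\big)\,dx\leq C\ell r^2 .
$$
The integral of $w^2$ over the same set is at most $|B_r|$, and \eqref{eq:area} follows.
\end{proof}

The rest of the proof of the gradient estimate follows the scheme of \cite{BDM}.

\begin{theorem}\label{thm:grad}
Let $u$ be a solution of \eqref{eq:main} on $B_R\subset\RR^3$, where the equation is smooth at infinity. Then
$$
|Du(0)|\leq\exp\left(C+\frac{Ch}{R}\right),\qquad h=\min\big\{\sup u-u(0),\ u(0)-\inf u\big\}.
$$
\end{theorem}

\begin{remark}
The exponential form cannot be improved, even for minimal surfaces \cite{Finn2}.
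\end{remark}

\begin{proof}
The function $-u(-x)$ solves the same equation, so we may suppose $h=\sup u-u(0)<\infty$. By scaling we may take $R=12$ and $u(0)=0$.

The Michael--Simon inequality \cite{MS} gives $\|\varphi\|_{L^6}^2\leq C\int(|\nabla\varphi|^2+H^2\varphi^2)\,d\mu$ for $\varphi$ with compact support in $\Sigma$. By \eqref{eq:stab} the term containing $H$ can be dropped, so the Euclidean Sobolev inequality holds on $\Sigma$ with a uniform constant. As $v\geq0$ and $\dv(M\nabla v)\geq0$, Moser iteration gives
\begin{equation}\label{eq:moser}
v(0)\leq C\int_{\Sigma\cap\BB_1}v\,d\mu .
\end{equation}

By \eqref{eq:area}, the part of $\Sigma$ in $B_3\times[-3,\infty)$ has area at most $C(1+h)$. So if $G=\Sigma\cap(B_2\times[-2,\infty))$, then \eqref{eq:stab} gives
$$
\int_G\big(1+|A|^2+|\nabla v|^2\big)\,d\mu\leq C(1+h).
$$
In \eqref{eq:height} take $f=\eta v$, where $\eta(x)$ is a cutoff function for $B_1$ supported in $B_2$. Let $\tau$ be bounded and non-decreasing, with $\tau=0$ for $z\leq-2$ and $\tau'=1$ on $[-1,1]$. Since $wv\leq1$,
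$$
\int_{\Sigma\cap\BB_1}(1-w^2)v\,d\mu\leq C\int_G\big(wv|A|+wv+|\nabla v|\big)\,d\mu\leq C(1+h).
$$
Also $\int_{\Sigma\cap\BB_1}w^2v\,d\mu\leq C$. Hence $v(0)\leq C(1+h)$ by \eqref{eq:moser}.
\end{proof}

\begin{corollary}\label{cor:dirichlet}
Let $\Omega\subset\RR^3$ be smooth, bounded and uniformly convex. For any continuous boundary data, \eqref{eq:main} has a unique solution in $C(\overline\Omega)\cap C^\infty(\Omega)$.
\end{corollary}

\begin{proof}
Approximate the data uniformly by smooth functions. The corresponding solutions (see the appendix) converge uniformly by the comparison principle, and smoothly in the interior by Theorem \ref{thm:grad}. Uniqueness also follows from the comparison principle.
\end{proof}

\section{Limits of solutions}\label{sec:limits}

In this section we study limits of the subgraphs of solutions defined on larger and larger balls. We begin with a measure estimate. Sliding convex bodies against a solution is an idea of Alexandrov, Bakelman and Pucci; see Savin \cite{Savin}, and Du, Mooney, Yang and Zhu \cite{DMYZ} for a version on anisotropic minimal surfaces which is close to ours. We apply it to all vertical translates of the graph at once, and so obtain bounds on volume.

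Let $U(x,z)=u(x)-z$, and regard $\nu$ and $A$ as functions on $\RR^4$ which are independent of $z$. For a solid ellipsoid $K$ with support function $F$, let $\rho(\theta)$ be the restriction of $D^2F(\theta)$ to $\theta^\perp$. This is the inverse of the shape operator of $\partial K$ at the point $DF(\theta)$ where the outer unit normal is $\theta$.

\begin{lemma}\label{lem:abp}
Let $G\subset\RR^4$ be compact, with $U$ defined near $G+K$. Let $\mathcal T$ be the set of points where $U$ attains its maximum over $Y+K$ for some $Y\in G$. Then $|A|\leq C|\rho(-\nu)^{-1}|$ on $\mathcal T$, and
$$
|G|\leq\int_{\mathcal T}\Big(1+\tfrac13\tr\big(\rho(-\nu)A\big)\Big)^3\,dX .
$$
\end{lemma}

\begin{proof}
Since $DU=-\nu/w$ does not vanish, a maximum point $X$ lies on the boundary of $Y+K$, and the outer normal there is $-\nu$. Hence $Y=X-DF(-\nu(X))$. The second order condition at $X$ is $A\geq-\rho(-\nu)^{-1}$, and with \eqref{eq:geom} this bounds $|A|$. The derivative of the map $X\mapsto Y$ is $I+D^2F(-\nu)D\nu$. The second term takes values in $\nu^\perp$, so the Jacobian is the determinant of $I+\rho(-\nu)A$ on $\nu^\perp$, a matrix with non-negative eigenvalues. The result follows from the area formula and the inequality between arithmetic and geometric means.
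\end{proof}

Let $E=\{U>0\}$ be the subgraph, and suppose $u$ is defined on $B_{2r}(x_0)$. Apply the lemma with $K=\overline{\BB}_{r/2}$ and $G=\overline\BB_{r/2}(X_0)$, where $X_0=(x_0,z_0)$. Every $Y+K$ contains $X_0$, so $U\geq U(X_0)$ on $\mathcal T$, and the integrand is bounded. The same argument applies to $-u(-x)$. We conclude that
\begin{equation}\label{eq:density}
|\BB_r(X_0)\cap E|\geq cr^4\ \text{ if }X_0\in\overline E,\qquad
|\BB_r(X_0)\setminus E|\geq cr^4\ \text{ if }X_0\notin E.
\end{equation}

\begin{definition}
Let $\LL$ be the class of all limits in $L^1_{\rm loc}(\RR^4)$ of the subgraphs $E_j$ of solutions $u_j$ on balls $B_{R_j}(0)$ with $R_j\to\infty$.
\end{definition}

By \eqref{eq:area} any such sequence has a convergent subsequence, and the limit has perimeter at most $Cr^3$ in every ball of radius $r$. The class $\LL$ is compact, and is invariant under translations, dilations and $E\mapsto-(\RR^4\setminus E)$.

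The bounds \eqref{eq:density} have the usual consequences. Each $E\in\LL$ has an open representative, which we always use, that satisfies \eqref{eq:density} and whose boundary has measure zero and is the support of the perimeter measure. Each compact subset of $E$ lies in $E_j$ for large $j$, and each compact set disjoint from $\overline E$ is eventually disjoint from $\overline{E_j}$. Thus the graphs $\Sigma_j$ converge to $\partial E$ locally in the Hausdorff sense. The same statements hold for convergent sequences in $\LL$. We call $\emptyset$ and $\RR^4$ \emph{trivial}.

\begin{lemma}\label{lem:cyl}
If $E\in\LL$ is non-trivial and invariant under vertical translations, then $E$ is a half-space.
\end{lemma}

\begin{proof}
\noindent{\bf Step 1:} \emph{The approximating graphs can be chosen with $\int|A|^2d\mu\to0$ locally.}

Given a positive integer $r$, put $N=r^2$, $s=2^Nr$ and $\ell=Ns$. Let $\eta(x)$ equal $1$ on $B_r$, vanish outside $B_s$, and be a linear function of $\log|x|$ in between. Let $\zeta(z)$ equal $1$ on $[-\ell,\ell]$ and vanish outside $[-2\ell,2\ell]$, with $|\zeta'|\leq1/\ell$. For large $j$ we can use $\varphi=\eta\zeta$ in \eqref{eq:stab}, and apply \eqref{eq:area} on each of the $N$ dyadic annuli, to get
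$$
\int_{\Sigma_j\cap(B_r\times[-\ell,\ell])}|A|^2\,d\mu\leq\frac{C\ell}{N}+\frac{Cs^2}{\ell}\leq\frac{C\ell}N .
$$
So $[-\ell,\ell]$ has a subinterval of length $2r$ over which the integral is at most $Cr/N=C/r$. Choose $j$ so large that also $E_j$ and $E$ differ by a set of measure at most $1/r$ in $B_r\times[-\ell,\ell]$, and translate vertically to centre this subinterval at $0$. Since $E$ is unchanged, letting $r\to\infty$ gives the required sequence. By \eqref{eq:area} we also have $\int|A|\,d\mu\to0$ locally.

\smallskip
\noindent{\bf Step 2:} \emph{$\partial E$ is a union of hyperplanes.}

As in the theory of curvature varifolds \cite{Hutchinson}, let $V_j$ be the image of the area measure of $\Sigma_j$ under $X\mapsto(X,\nu)$. A subsequence converges to a measure $V$ on $\RR^4\times S^3$. Its projection to $\RR^4$ is supported in $\partial E$ and dominates the perimeter measure of $E$, so $\spt V$ projects onto $\partial E$.

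For any test function $\psi(X,\nu)$ and smooth vector field $\xi(\nu)\perp\nu$, the identity $\int_{\Sigma_j}\dv(\psi\xi)\,d\mu=0$ and Step 1 give $\int\xi\cdot D_X\psi\,dV=0$. Hence $V$ is invariant under $(X,\nu)\mapsto(X+\xi(\nu),\nu)$. Disintegrating with respect to $\nu$, we see that $V$ is a superposition of the area measures of oriented hyperplanes. In particular, if $(X,\nu)\in\spt V$ then $(X+\nu^\perp)\times\{\nu\}\subset\spt V$.

\smallskip
\noindent{\bf Step 3:} \emph{These hyperplanes are parallel.}

If not, then after a translation $\spt V$ contains $(0,\nu_1)$ and $(0,\nu_2)$, where $\nu_1,\nu_2$ span a two-plane $\Pi$. Let $p$ be the orthogonal projection onto $\Pi^\perp$, and fix $\delta>0$ small compared with the angle between the lines $\RR\nu_1$ and $\RR\nu_2$. For $i=1,2$ choose a smooth $\psi_i\geq0$ which is positive at $(0,\nu_i)$ and supported in $\{|X|<\delta,\ |\nu-\nu_i|<\delta\}$.

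For $q\in\Pi^\perp$, the field $\xi=q-\frac{q\cdot\nu}{\nu_i\cdot\nu}\nu_i$ is orthogonal to $\nu$ and has $p\xi=q$. So for any test function $g$ on $\Pi^\perp$,
$$
\int (D_qg)(pX)\,\psi_i\,dV_j=-\int_{\Sigma_j}g(pX)\dv(\psi_i\xi)\,d\mu ,
$$
and the right side is bounded by a multiple of $\sup|g|$, uniformly in $j$. The images of $\psi_iV_j$ on $\Pi^\perp$ therefore have densities $\Theta^i_j$ which are bounded in $BV$, and these converge in $L^1$ to the density of the image of $\psi_iV$. By Step 2 that density has a positive lower bound near $0$. Hence the set where $\Theta^1_j$ and $\Theta^2_j$ are both positive has measure bounded away from zero.

By Step 1 and the coarea formula there are $\delta^i_j\in(\delta,2\delta)$ such that the sets
$$
\Gamma^i_j=\big\{X\in\Sigma_j\cap\BB_1:\ |\nu-\nu_i|=\delta^i_j\big\}
$$
have two-dimensional measure tending to zero. So for large $j$ there is $y\in\Pi^\perp$ such that the plane $y+\Pi$ misses $\Gamma^1_j\cup\Gamma_j^2$, and for each $i$ contains a point of $\Sigma_j\cap\BB_\delta$ where $|\nu-\nu_i|<\delta$. Through that point passes a curve in $\Sigma_j\cap(y+\Pi)$, along which $|\nu-\nu_i|<2\delta$ for as long as it stays in $\BB_1$. The curve is therefore almost parallel to the line $\nu_i^\perp\cap\Pi$, and it reaches $\partial\BB_1$ in both directions. The two curves must cross. At the crossing $\nu$ is within $2\delta$ of both $\nu_1$ and $\nu_2$, which is impossible.

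\smallskip
\noindent{\bf Step 4:} \emph{There is only one hyperplane.}

We now have $E=\{X\cdot\theta\in J\}$ for a unit vector $\theta$ and an open set $J\subset\RR$. The perimeter bound shows that $\partial J$ is finite. Suppose it has at least two points. Using the symmetries of $\LL$, and reversing $\theta$ if necessary, we may assume that $J\cap(-\infty,1+2\delta)=(0,1)$ for some $\delta\in(0,1)$.

Choose an ellipsoid $K$ with an axis parallel to $\theta$, such that $DF(\theta)=0$ and $\rho(\theta)=a(-\theta)$. For large $R$ apply Lemma \ref{lem:abp} to $u_j$, with the ellipsoid $RK$ and
$$
G=\big\{Y:\ \tfrac\delta2\leq Y\cdot\theta\leq1+\delta,\ |Y-(Y\cdot\theta)\theta|\leq R\big\}.
$$
For large $j$ every $Y+RK$ meets $E_j$, so $\mathcal T\subset E_j$. As $X\cdot\theta\leq1+\delta$ on $\mathcal T$, it follows that $-\varepsilon_j\leq X\cdot\theta\leq1+\varepsilon_j$ there, with $\varepsilon_j\to0$.

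Each maximum point is thus at depth at most $3$ below the top point $Y$ of its ellipsoid. So $|X-Y|\leq CR^{1/2}$ and $|\nu+\theta|\leq CR^{-1/2}$. The tensor $\rho(-\nu)$ for $RK$ is then $R\,a(\nu)+O(R^{1/2})$, and $|A|\leq C/R$. By \eqref{eq:geom} the integrand in Lemma \ref{lem:abp} is at most $1+CR^{-1/2}$. Letting $j\to\infty$ gives
$$
\big(1+\tfrac\delta2\big)R^3\leq\big(1+CR^{-1/2}\big)\big(R+CR^{1/2}\big)^3,
$$
which is false for large $R$.
\end{proof}

A general limit lies between two cylinders, as in Miranda's theory of generalised solutions \cite{Giusti}.

\begin{theorem}\label{thm:smooth}
If $E\in\LL$ is non-trivial, then $\partial E$ is either a vertical hyperplane or the graph of a smooth solution of \eqref{eq:main} over a convex open set. In particular it is smooth and connected.
\end{theorem}

\begin{proof}
The sets $E+te$ increase with $t$. Their limits as $t\to-\infty$ and $t\to\infty$ are cylinders $P\times\RR$ and $Q\times\RR$ in $\LL$, and $E$ lies between them. By Lemma \ref{lem:cyl}, each of $P$ and $Q$ is empty, an open half-space, or $\RR^3$. If $P=Q$ then $E$ is a vertical half-space, so suppose $P\neq Q$. Then $\overline P\subset Q$.

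Let $(x_0,z_0)\in\partial E$. If $x_0\in Q$, there are a closed ball $B$ about $x_0$ and a number $t$ with $B\times\{-t\}\subset E$, so $u_j>-t$ on $B$ for large $j$. If $x_0\notin Q$ then $x_0\notin\overline P$, and in the same way $u_j<t$ near $x_0$. In either case Theorem \ref{thm:grad} gives
$$
|Du_j|\leq\exp\big(C'(1+|u_j|)\big)
$$
near $x_0$, with $C'$ independent of $j$. There are points $x_j\to x_0$ with $u_j(x_j)\to z_0$. Integrating along segments from $x_j$, we find that $u_j$ and $Du_j$ are uniformly bounded on a neighbourhood of $x_0$. So $u_j$ converges smoothly there to a solution, whose graph is the part of $\partial E$ over that neighbourhood. This also shows that $x_0\in Q\setminus\overline P$.

Conversely, the vertical line over any point of the convex set $Q\setminus\overline P$ meets both $E$ and its complement, and therefore meets $\partial E$.
\end{proof}

The next result uses the sliding method, in the form found in \cite{BHM}.

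\begin{corollary}\label{cor:slab}
If $E\in\LL$ is non-trivial and $\partial E$ lies between two parallel hyperplanes, then $E$ is a half-space.
\end{corollary}

\begin{proof}
By \eqref{eq:density} with large $r$, the two sides of the slab cannot both lie in $E$ or both in its complement. So we may assume $\{X\cdot\theta<-1\}\subset E\subset\{X\cdot\theta<1\}$. Fix a vector $\xi$ with $\xi\cdot\theta>0$. Let $s_0\geq0$ be the least number such that $E\subset E+s\xi$ for all $s\geq s_0$.

Suppose $s_0>0$. Then there are $s_k\uparrow s_0$ and $Y_k\in E$ with $Y_k-s_k\xi\notin E$. Since $E\subset E+s_0\xi$, we have $Y_k-s_0\xi\in E$ and $Y_k+(s_0-s_k)\xi\notin E$. So the distances of $Y_k$ and $Y_k-s_0\xi$ from $\partial E$ tend to zero. A subsequence of $E-Y_k$ converges to some $E'\in\LL$ with $E'\subset E'+s_0\xi$, and the boundaries of these two sets touch at the origin. By Theorem \ref{thm:smooth} and the strong maximum principle the boundaries coincide. This is impossible, because $\partial E'$ lies in a slab orthogonal to $\theta$.

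Thus $E\subset E+\xi$ whenever $\xi\cdot\theta>0$, and $E$ is a half-space.
\end{proof}

\section{Estimate on the curvature}\label{sec:curv}

To pass from the smoothness of limits to an estimate, we use an improvement of flatness in the manner of De Giorgi and of \cite{Savin}. A nearly vertical graph could a priori have several sheets close to a hyperplane, and Corollary \ref{cor:slab} is what excludes this. We say that $\Sigma$ is \emph{$\varepsilon$-flat at scale $r$} if $\Sigma\cap\BB_r\subset\{|X\cdot\theta|\leq\varepsilon r\}$ for some unit vector $\theta$.

\begin{lemma}\label{lem:flat}
There are $\varepsilon_0,\sigma\in(0,1)$, depending only on $a$, with the following property. If $u$ is a solution on $B_{2r}$ with $u(0)=0$, and $\Sigma$ is $\varepsilon$-flat at scale $r$ with $0<\varepsilon\leq\varepsilon_0$, then $\Sigma$ is $\varepsilon/2$-flat at scale $\sigma r$.
\end{lemma}

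\begin{proof}
Take $r=1$. The number $\sigma$ will be fixed below. Suppose the conclusion fails for graphs $\Sigma_j$, with $\varepsilon_j\to0$ and directions $\theta_j\to\theta$. Write $X=y+t\theta$ with $y\in\theta^\perp$. There are linear functions $l_j\to0$ such that $|t-l_j(y)|\leq2\varepsilon_j$ on $\Sigma_j\cap\BB_1$. By \eqref{eq:density}, after passing to a subsequence and reversing $\theta$ if necessary, $E_j$ contains the part of $\BB_1$ below this slab and misses the part above it. In particular $\Sigma_j\cap\BB_1$ has a point over every $y$ with $|y|\leq\frac34$.

For any points $X_j\in\Sigma_j\cap\BB_{7/8}$, each subsequential limit of $\varepsilon_j^{-1}(E_j-X_j)$ belongs to $\LL$. Its boundary contains $0$ and lies in a slab orthogonal to $\theta$, so it is $\theta^\perp$ by Corollary \ref{cor:slab}. Hence there are $\delta_j\to0$ such that $t-l_j(y)$ changes by at most $\delta_j\varepsilon_j$ between any two points of $\Sigma_j\cap\BB_{7/8}$ whose $y$ coordinates are within $\varepsilon_j$ of each other. A partition of unity at scale $\varepsilon_j$ now gives smooth functions $g_j$ on $\{|y|\leq\frac12\}$ with $|g_j-l_j|\leq2\varepsilon_j$ and
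$$
|t-g_j(y)|\leq\delta_j\varepsilon_j\quad\text{on }\Sigma_j\cap\BB_1\cap\{|y|\leq\tfrac12\}.
$$

For graphs $t=\phi(y)$ oriented by $\nu\cdot\theta>0$, Equation \eqref{eq:geom} is again an equation \eqref{eq:main} which is smooth at infinity. Let $\phi_j$ be its solution on $\{|y|\leq\frac12\}$ with boundary values $g_j$. Then $|\phi_j-l_j|\leq2\varepsilon_j$. At an interior maximum or minimum of $t-\phi_j(y)$ on the part of $\Sigma_j$ above, a translate of the graph of $\phi_j$ touches $\Sigma_j$. The normals agree there because $E_j$ lies below. The strong maximum principle therefore gives
\begin{equation}\label{eq:close}
|t-\phi_j(y)|\leq\delta_j\varepsilon_j\quad\text{on }\Sigma_j\cap\BB_1\cap\{|y|\leq\tfrac12\}.
\end{equation}

By Theorem \ref{thm:grad}, $\phi_j\to0$ smoothly on compact subsets of $\{|y|<\frac12\}$. So a subsequence of $(\phi_j-l_j)/\varepsilon_j$ converges locally uniformly to a function $f$ with $\tr(a(\theta)D^2f)=0$ and $|f|\leq2$, and $f(0)=0$ by \eqref{eq:close}. Thus $|f(y)-Df(0)\cdot y|\leq C_0|y|^2$ for $|y|\leq\frac14$, where $C_0\geq1$ depends only on the ellipticity constants of $a$. Take $\sigma=1/(4C_0)$. Then on $\Sigma_j\cap\BB_\sigma$,
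$$
|t-l_j(y)-\varepsilon_jDf(0)\cdot y|\leq\big(\tfrac\sigma4+o(1)\big)\varepsilon_j .
$$
So $\Sigma_j$ is $\varepsilon_j/2$-flat at scale $\sigma$ for large $j$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:curv}
Let $u$ be a solution of \eqref{eq:main} on $B_R\subset\RR^3$, where the equation is smooth at infinity. Then $|A|(0)\leq C/R$.
\end{theorem}

\begin{proof}
Otherwise there are solutions on $\overline B_1$ with $|A|(0)\to\infty$. Rescale each one about a point where $(1-|x|)|A|$ is largest. This gives solutions $u_j$ on $B_{R_j}$, with $R_j\to\infty$, such that
$$
u_j(0)=0,\qquad|A_j|(0)=1,\qquad|A_j|\leq2.
$$
A subsequence of $R_j^{-1/2}E_j$ converges to some $E\in\LL$ with $0\in\partial E$. By Theorem \ref{thm:smooth}, $\partial E$ is smooth at $0$. So there is $\delta>0$ such that $\Sigma_j$ is $\varepsilon_0$-flat at scale $\delta R_j^{1/2}$ for large $j$. Iterating Lemma \ref{lem:flat} shows that $\Sigma_j$ is $\varepsilon_j$-flat at scale $\sigma$, with $\varepsilon_j\to0$.

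Since $|A_j|\leq2$, each $\Sigma_j$ contains a graph with uniformly bounded gradient over a ball of fixed radius in its tangent space at $0$. By interior estimates a subsequence of these converges in $C^2$ near $0$. The limit lies in a hyperplane and has $|A|(0)=1$, which is a contradiction.
\end{proof}

Letting $R\to\infty$ gives Bernstein's theorem.

\begin{corollary}\label{cor:bernstein}
If \eqref{eq:main} is of mean curvature type and smooth at infinity, then every solution on $\RR^3$ is affine.
\end{corollary}

\section{Examples: Four or more variables}\label{sec:examples}

The entire graph of Mooney and Yang \cite{MY} shows that Theorem \ref{thm:curv} and Corollary \ref{cor:bernstein} fail for $n=4$, and adding variables gives the same for $n>4$. Their equation is variational, so it still has a gradient estimate. The following example shows that for $n\geq4$ this too can fail, so that the gradient estimate of \cite{Simon2D} does not extend to these dimensions.

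\begin{theorem}\label{thm:counter}
Let $n\geq4$, $\alpha\in(0,1)$ and $\varepsilon\in(0,1)$. There is an equation \eqref{eq:main} with $a^{ij}\in C^\infty(\RR^n)$, for which $a$ is of class $C^\alpha$ on the closed hemisphere and $|a-I|\leq\varepsilon$, and which has uniformly bounded smooth solutions $u_j$ on $B_1$ with $|Du_j(0)|\to\infty$.
\end{theorem}

\begin{proof}
Choose an odd integer $N\geq3$ with $1-2/N\geq\alpha$, and let
$$
u(x)=\big(\exp(-x_4)\,(x_1-x_2^2+x_3^2)\big)^{1/N}.
$$
This function is continuous, and it is smooth except on $\{x_1=x_2^2-x_3^2\}$. Its graph can also be written as
$$
x_1=\phi(x_2,\dots,x_n,z)=x_2^2-x_3^2+\exp(x_4)z^N .
$$
The upward normal is $\nu=(-1,q)/\sqrt{1+|q|^2}$, where $q=(q_2,\dots,q_n,q_z)=D\phi$. We use $q$ as a coordinate on the sphere near $-e_1$, so that the closed upper hemisphere is $\{q_z\geq0\}$.

On the graph $q_4=\exp(x_4)z^N$ and $q_z=N\exp(x_4)z^{N-1}$. For $z\neq0$ this gives
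$$
\Delta\phi=q_4+\frac{N-1}{N}\,\frac{q_z^2}{q_4}.
$$
For $|x_4|\leq1$ the ratio $s=q_4q_z^{-N/(N-1)}$ stays in a compact subset of $\RR\setminus\{0\}$. Choose $\chi\in C_c^\infty(\RR)$ equal to $1/s$ on that set, and define
$$
f(q)=q_z^{\frac{N-2}{N-1}}\,\chi\Big(q_4\,q_z^{-\frac N{N-1}}\Big),\qquad\beta(q)=q_4+\frac{N-1}Nf(q),
$$
with $f=0$ when $q_z=0$. Since $\phi_{33}=-2$, we have
\begin{equation}\label{eq:phi}
\Delta\phi+\tfrac12\beta(D\phi)\,\phi_{33}=0 .
\end{equation}
The function $f$ is smooth for $q_z>0$, and for $0<q_z\leq1$ it satisfies $|f|\leq Cq_z^{(N-2)/(N-1)}$ and $|Df|\leq Cq_z^{-2/(N-1)}$. For two points at distance $d\leq1$, use the first bound if one of them has $q_z\leq d^{(N-1)/N}$, and the second otherwise. This shows that $f$ is H\"older continuous with exponent $1-2/N$ near $q=0$.

Equation \eqref{eq:phi} has the form \eqref{eq:geom} for a field $a_0(\nu)$ defined near $-e_1$, with $a_0(-e_1)=I$. Patch $a_0$ to the identity using a smooth cutoff function which equals $1$ near $-e_1$ and has small support. The resulting field $a$ has the stated properties. On a small ball $B_r$, the function $u$ solves the corresponding equation \eqref{eq:main} wherever it is smooth.

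Let $u_j$ be the smooth solutions on $\overline B_r$ whose boundary values are smooth functions converging uniformly to $u$. At a singular point $u$ behaves like $x_1^{1/N}$ in the $x_1$ direction, so no smooth function touches it from above or below. Interior extrema of $u-u_j$ therefore occur only where $u$ is smooth, and the strong maximum principle gives
$$
\sup_{B_r}|u-u_j|\leq\sup_{\partial B_r}|u-u_j|\to0 .
$$
As $u$ is not Lipschitz on $B_{r/2}$, there are points of $B_{r/2}$ at which $|Du_j|\to\infty$. Translating these to the origin and rescaling completes the proof.
\end{proof}

The same comparison shows that this equation has no classical solution on $B_r$ with the continuous boundary values $u|_{\partial B_r}$, in contrast with Corollary \ref{cor:dirichlet}.

\appendix
\section{Results from elliptic theory}\label{sec:appendix}

We first solve the two linear equations used in Section \ref{sec:div}. Both arguments are classical. All tensors are smooth, and $\bar\nabla$ is the connection of the round metric on $S^2$.

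\begin{lemma}\label{lem:adjoint}
If $\tilde\gamma$ is symmetric and positive definite, there is a smooth function $m>0$ on $S^2$ with $\bar\nabla_i\bar\nabla_j(m\tilde\gamma_{ij})=0$.
\end{lemma}

\begin{proof}
The operator $Lf=\tilde\gamma_{ij}\bar\nabla_i\bar\nabla_jf$ has index zero, and its kernel consists of the constants. So the kernel of $L^*$ is spanned by one smooth function $m$, and the range of $L$ is $m^\perp$. If $m$ changed sign, the range would contain a positive function, which is impossible since $Lf\leq0$ at a maximum of $f$. We may therefore take $m\geq0$, and then $m>0$ by the strong maximum principle.
\end{proof}

\begin{lemma}\label{lem:hopf}
If $\beta$ and $\gamma$ are symmetric and $\gamma$ is positive definite, there are a one-form $Z$ and a function $f$ on $S^2$ with $\frac12(\bar\nabla_iZ_j+\bar\nabla_jZ_i)=\beta_{ij}+f\gamma_{ij}$.
\end{lemma}

\begin{proof}
Regard $\gamma$ as a Riemannian metric, and let $\mathcal DZ$ be the $\gamma$-trace-free part of the symmetrised derivative of $Z$. We must show that $\mathcal D$ is surjective. The connection $\bar\nabla$ differs from that of $\gamma$ by a tensor, so up to terms of order zero $\mathcal D$ is the conformal Killing operator of $\gamma$. It is therefore elliptic, and up to terms of order zero its adjoint is minus the $\gamma$-divergence.

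An element of the kernel of the adjoint is thus the real part of a quadratic differential $q\,d\zeta^2$ which satisfies $|\partial_{\bar\zeta}q|\leq C|q|$ locally in isothermal coordinates for $\gamma$. If $q\not\equiv0$, the similarity principle \cite{Vekua} shows that its zeros are isolated and have positive order. But the orders of the zeros of a quadratic differential on the sphere add up to $-4$. So $q=0$, as in Hopf's argument \cite{Hopf}.
\end{proof}

We have also used three standard facts from \cite{GT}, valid for \eqref{eq:main} in any dimension whenever $a^{ij}$ is smooth and positive definite.
\begin{enumerate}
\item The difference of two solutions satisfies a linear elliptic equation with no term of order zero, and so obeys the strong maximum principle.
\item A bound on the gradient gives interior bounds on all higher derivatives, by \cite[Theorem 13.6]{GT} and the Schauder estimates.
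\item The Dirichlet problem with smooth data on a smooth, bounded, uniformly convex domain has a solution which is smooth up to the boundary. Indeed, affine barriers bound the gradient on the boundary, the derivatives $D_ku$ obey the maximum principle, and \cite[Theorem 13.8]{GT} applies.
\end{enumerate}

\end{document}
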